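\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{smt}{Defect Relation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{examples*}{Examples}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\J}{\mathbb A}
\newcommand{\K}{\mathbf K}
\newcommand{\PP}{\mathbf P}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
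\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}

\title[The optimal degree for $k$-hyperbolicity]
{The optimal degree for $k$-hyperbolicity\\ of complements of general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C\log n\le k\le n$, where $C$ is an absolute constant. We prove that the
complement of a Zariski general hypersurface of degree $d$ in $\PP^n$ receives
no holomorphic map of rank $k$ from $\C\times\B^{k-1}$ if and only if
$d\ge 2n+2-k$. For general complete intersections of small codimension we obtain
the same hyperbolicity property under Ein's algebraic bound on the degrees. We
also prove a truncated defect relation for maps of rank $k$. The proof combines
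one auxiliary polynomial in jets of several variables with slope estimates on
the universal family.
\end{abstract}

\maketitle

\section*{Introduction}

A complex manifold $Y$ is \textsl{$k$-analytically hyperbolic} if every
holomorphic map $\C\times\B^{k-1}\to Y$ has rank less than $k$ at every point.
For $k=1$ this is Brody hyperbolicity. In general it says that no holomorphic
family of entire curves sweeps out a set of dimension $k$. The conjectures of
Green--Griffiths and Lang predict this property when all subvarieties of $Y$ of
dimension at least $k$ are of (logarithmic) general type; see~\cite{Dem97}.

For generic equations the algebraic side is well understood. By Ein~\cite{Ein88},
the $k$-dimensional subvarieties of a very general complete intersection of
multidegree $(d_1,\dots,d_c)$ in $\PP^n$ are of general type if
$\sum d_l\ge 2n+2-k-c$. Pacienza and Rousseau~\cite{PR07} proved the logarithmic
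statement for complements of very general hypersurfaces of degree
$d\ge 2n+2-k$. One therefore expects these complements to be $k$-analytically
hyperbolic. For $k=n$ this follows from the theory of Carlson and
Griffiths~\cite{CG72}. For $k=1$ it is the logarithmic Kobayashi conjecture in
its optimal form.

Between these two ends, the known results need much larger degrees.
Etesse~\cite{Ete19}, extending~\cite{BD18,Xie18}, obtained $k$-hyperbolicity
from the ampleness of $\Lambda^k\Omega$, for complete intersections of
codimension at least $n/(k+1)$ and of degrees at least exponential in $n$. As he
observes, this consequence also follows from the Kobayashi hyperbolicity of
general hypersurfaces~\cite{Bro17,Den20}, which is now known in polynomial
degree~\cite{BK24}; for complements see~\cite{BD19}. Very recently Guo, Hou and
Xie~\cite{GHXa} reached the optimal degrees $2n-2$ and $2n+1$ for $k=1$, for $n$
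large and for almost every equation in the sense of Lebesgue measure. They have
also announced the Green--Griffiths--Lang conjecture for surfaces~\cite{GHXb}.
Theorems on Kobayashi hyperbolicity cannot apply to complements of degree
$n+2\le d\le 2n$, because these do contain entire curves. This is the range
studied here.

\subsubsection*{Main results}
Throughout, \textsl{general} means outside a proper Zariski closed subset of the
space of equations, and $n\ge2$.

\begin{mainthm}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item Let $C\log n\le k\le n$. The complement of a general hypersurface of
degree $d$ in $\PP^n$ is $k$-analytically hyperbolic if and only if
\[ d\ge 2n+2-k. \]
\item Let $Cc\log n\le k\le n-c$ and $d_1,\dots,d_c\ge C\log n$. A general
complete intersection of multidegree $(d_1,\dots,d_c)$ in $\PP^n$ is
$k$-analytically hyperbolic if
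\[ d_1+\dots+d_c\ge 2n+2-k-c. \]
\end{enumerate}
\end{mainthm}

\begin{examples*} Let $n$ be large.
\begin{enumerate}
\item The complement of a general hypersurface of degree $n+3$ is
$(n-1)$-analytically hyperbolic, and this fails in degree $n+2$. In particular
it receives no nondegenerate map from $\C^{n-1}$. The least degree with this
last property is asked for in~\cite[Sect.~5.3]{MHJM}.
\item If $n+1\le d\le 2n-C\log n$, the largest dimension swept out by a family
of entire curves in the complement of a general hypersurface of degree $d$ is
exactly $2n+1-d$.
\end{enumerate}
\end{examples*}

The same argument counts intersections. Write $T_f$ for the characteristic
function and $N_f^{[m]}$ for the counting function truncated at level $m$.

\begin{smt}
There is an absolute constant $C_0$ with the following property. Let
$0<\varepsilon\le1$, let $d_1,\dots,d_q$ be degrees with maximum $d$, and let
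$m,k$ be positive integers such that
\begin{equation}\label{eq:hyp}
m\ge C_0\log\frac{n\log d}{\varepsilon},\qquad \min_l d_l\ge 2m+1,\qquad
7qm\le k\le n.
\end{equation}
Let $D_1,\dots,D_q\subset\PP^n$ be general hypersurfaces of these degrees. Every
meromorphic map $f\colon\C^p\dashrightarrow\PP^n$ of rank at least $k$, with
image not contained in $\bigcup D_l$, satisfies
\[
\Bigl(\sum_l d_l-(1+\varepsilon)(2n+1-k)\Bigr)T_f(r)\le\sum_l N_f^{[m]}(r,D_l)
\]
for all $r$ outside a set of finite measure.
\end{smt}

The map $f$ may be algebraically degenerate. The number $2n+1-k$ is the one in
Nochka's theorem for hyperplanes~\cite{Noc83}, with the rank of $f$ in place of
the dimension of its linear span. For curves and general hypersurfaces of high
degree, see~\cite{HVX19}.

Two limitations should be stated. The method does not reach the values
$k<C\log n$. It also gives analytic hyperbolicity only, and not the stronger
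infinitesimal property considered in~\cite{Ete19}.

\subsubsection*{Key arguments of the proof}
Following McQuillan~\cite{McQ98}, we replace the transcendental map by a degree
function on line bundles. Heights obtained in this way are also central
in~\cite{GHXa}. We use jets in several variables, as in~\cite{PR11,Ete23}. Jets
of order $m$ in $m$ variables have exponentially many coordinates. A count of
monomials in the style of~\cite{FW94,RV20} then gives a jet differential whose
twist is optimal up to an exponentially small error.

We differentiate this differential along the universal family, which is the
method of Ein, Voisin and Siu~\cite{Ein88,Voi96,Siu04}. Global vector fields on
jet spaces have poles that grow with the order, and this would destroy the
optimal bound. The main new point is that only vector fields along the given map
are needed, and that the rank of the map leaves room to choose the jet. For a
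generic choice, each derivative costs a single pole, whatever the order. Extra
poles appear only where the differential of the map degenerates, and they are
compensated by the positivity which this degeneration gives to the tangent sheaf
of the image.

\subsubsection*{Organization of the paper}
Section~\ref{se:slopes} collects facts on slopes and multiplicities.
Section~\ref{se:outline} states the algebraic inequality behind both theorems
and outlines its proof, which is given in Section~\ref{se:proof}.
Section~\ref{se:appl} deduces the theorems.

\section{Degrees, slopes and multiplicities}\label{se:slopes}

\subsection{Degrees and slopes}
Let $U$ be a smooth irreducible quasi-projective complex variety with function
field $\K$. A \textsl{degree} on $U$ is a nonzero homomorphism
$\deg\colon\Pic(U)\to\R$ which is nonnegative on effective divisors. The degree
of a coherent sheaf is that of its determinant. We freely remove closed subsets
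of codimension at least two from $U$.

Let $Z$ be a smooth projective compactification of $U$. The induced
homomorphism on $\Pic(Z)$ kills numerically trivial bundles, because their
twists by an ample bundle are all ample. It is therefore intersection with a
movable curve class, which vanishes on the boundary divisors. So the slope theory
of~\cite{GKP16} applies. A torsion-free sheaf $\cE$ has a Harder--Narasimhan
filtration and \textsl{slopes} $\mu_1\ge\dots\ge\mu_{\rank\cE}=\mu_{\min}(\cE)$,
counted with multiplicity. Let $\cE^{\ge\lambda}$ be the largest subsheaf with
$\mu_{\min}\ge\lambda$. For a nonzero vector $\xi$ of the generic fibre
$\cE_\K$, let $\mu(\xi)$ be the largest $\lambda$ with
$\xi\in\cE^{\ge\lambda}_\K$. Define the \textsl{excess} by
\[
\ex(\cE)=\sum_i\max(0,-\mu_i-1)
=\max_{\cE\twoheadrightarrow\mathcal Q}\,(-\deg\mathcal Q-\rank\mathcal Q).
\]
We use the following facts.
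\begin{enumerate}[(S1)]
\item $\mu_{\min}$ does not decrease under generically surjective morphisms. A
lower bound for $\mu_{\min}$ is preserved by extensions.
\item $\mu_{\min}$ is additive on tensor products modulo
torsion~\cite[Theorem~4.2]{GKP16}. So if a multilinear morphism from
$\cE_1\times\dots\times\cE_r$ to a line bundle $\cL$ is nonzero on
$(\xi_1,\dots,\xi_r)$, then $\sum\mu(\xi_i)\le\deg\cL$.
\item The excess is subadditive in extensions. If $\cE\subset\cG$ have the same
rank and $\mu_{\min}(\cG)\ge-1$, then $\ex(\cE)\le\deg(\cG/\cE)$.
\end{enumerate}
Facts (S1) and (S3) follow at once from the descriptions of $\mu_{\min}$ and
$\ex$ by quotients.

\subsection{Transverse bases}
Let $N$ be a finite-dimensional $\K$-vector space with a decreasing filtration
$N^{\ge\lambda}=\{\mu\ge\lambda\}\cup\{0\}$. A basis $(n_i)$ with real labels
$\mu_i$ is \textsl{transverse} if, for every $\lambda$, the $n_i$ with
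$\mu_i<\lambda$ give a basis of $N/N^{\ge\lambda}$. The labels are then the
jumps of the filtration, with multiplicity.

\begin{lemma}\label{lem:basis}\mbox{}
\begin{enumerate}[\upshape(i)]
\item Suppose $\mu\le0$. Every family spanning $N/N^{\ge0}$ has a subfamily,
with negative labels, such that any completion of it to a basis by vectors
labelled $0$ is transverse.
\item Every family spanning $N^*$ contains the coordinates of a transverse basis.
\item Let $Q\ne0$ be a homogeneous polynomial on $N$. Suppose that
$\sum\mu(\xi_j)\le\lambda_0$ whenever the polarization of $Q$ is nonzero on
$(\xi_j)$. Then, in any transverse basis, $Q$ has a monomial $y^\gamma$ with
$\sum\gamma_i\mu_i\le\lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), extend a basis of $N/N^{\ge\lambda}$ step by step as $\lambda$
increases. For (ii), extend a basis of $(N^{\ge\lambda})^*$ as $\lambda$
decreases. For (iii), choose a monomial $y^\gamma$ of $Q$ minimizing
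$\sum\gamma_i\mu_i$. Subtracting from $n_i$ a combination of basis vectors with
smaller labels gives a vector $n_i'\in N^{\ge\mu_i}$. By minimality, the
polarization has the same value on the $n'_i$ as on the $n_i$, each repeated
$\gamma_i$ times. This value is nonzero, so
$\sum\gamma_i\mu_i\le\sum\gamma_i\mu(n_i')\le\lambda_0$.
\end{proof}

\subsection{Multiplicities in families}
The next lemma is standard; compare~\cite{EKL95}.

\begin{lemma}\label{lem:mult}
Let $P\neq0$ be a polynomial on a product $\J\times S$ of complex affine spaces.
For general $F\in S$ one has $\mult_xP(\cdot,F)=\mult_{(x,F)}P$ for all points
$x$ of $\J$, over any field extension of $\C$.
\end{lemma}

\begin{proof}
For $\nu\le\deg_xP+1$, let $Y_\nu$ be the closed set where
$\mult_xP(\cdot,F)\ge\nu$. A general point of a component of $Y_\nu$ dominating
$S$ lies on a local holomorphic section $x=\sigma(F)$ contained in $Y_\nu$. Then
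$P(\sigma(F)+\xi,F)\in(\xi)^\nu$, so $P$ has multiplicity at least $\nu$ along
the whole component. It suffices to remove from $S$ the closures of the images of
the other components, and the locus where $P(\cdot,F)=0$.
\end{proof}

\section{Outline of the proof}\label{se:outline}

\subsection{Setting and notation}
Fix data satisfying~\eqref{eq:hyp}, and put $\eta=\varepsilon/8$. Let
$E=\C^{n+1}$, with basis $\ee_0,\dots,\ee_n$ and coordinates $X_0,\dots,X_n$.
Let $S_j$ be the space of forms of degree $j$ on $E$, and let
$S=\prod_lS_{d_l}$. The open set $S^\circ\subset S$ consists of the
$F=(F_1,\dots,F_q)$ defining smooth hypersurfaces with normal crossings.

Let $A=\C[t_1,\dots,t_m]/(t)^{m+1}=\bigoplus_{j=0}^mA_j$, with maximal ideal
$\mm$. Put
\[
L_j=\dim A_j,\qquad L=\dim A=\binom{2m}{m},\qquad
\Lambda=\sum_{j=1}^m\frac{L_j}{j}.
\]
Then $L_m=L/2$, $L_{j-1}\le\frac23L_j$ and $\Lambda\ge L_m/m\ge2^m/(2m)$. We take
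$C_0$ so large that~\eqref{eq:hyp} implies
\begin{equation}\label{eq:m}
3(n+1)m^2\Bigl(\frac23\Bigr)^{m/2}\le\eta,\qquad
2q\,\exp\Bigl(-\frac{\eta^2\Lambda}{16}\Bigr)
\Bigl(\frac{6d(n+1)m}{\eta}\Bigr)^{n+1}<\frac13.
\end{equation}
This is possible since $q\le n$ and $\Lambda$ is exponential in $m$. The first
inequality also gives $(n+1)m\le\eta\Lambda$.

The jet space is $\J=E\otimes A$. Its coordinates are $x_b$, where $b=(i,\beta)$
corresponds to $\ee_i\otimes t^\beta$, and we put $|b|=|\beta|$. Let $\J^\circ$
be the open set $x(0)\ne0$. Write
\[
u_l(x,F)=F_l(x(t))=\sum_\beta u_{l,\beta}(x,F)\,t^\beta .
\]

\subsection{The model situation}

\begin{definition}\label{def:jet}
A \textsl{family of jets of rank $k$} for $F\in S^\circ$ consists of:
\begin{itemize}
\item a variety $U$ with a degree, and a line bundle $H$ with $\deg H=1$;
\item a section $\Phi$ of $H\otimes E\otimes\C[z_1,\dots,z_k]/(z)^{m+1}$ such
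that $\Phi(0)$ vanishes nowhere and
$\Phi(0),\partial_1\Phi(0),\dots,\partial_k\Phi(0)$ are generically independent;
\item effective divisors $\Delta_l$ with $\deg\Delta_l\le d_l+1$, such that all
coefficients of $F_l(\Phi)$ are sections of $H^{d_l}(-\Delta_l)$.
\end{itemize}
We put $\Delta=\sum_l\Delta_l$ and $\rho=\deg\Delta$.
\end{definition}

\begin{theorem}\label{thm:alg}
Assume~\eqref{eq:hyp}. For general $F\in S$, every family of jets of rank $k$
satisfies
\[ \rho<(1+\varepsilon)(2n+1-k). \]
\end{theorem}

\subsection{Where the constant comes from}
We construct a polynomial $P(x,F)$ whose monomials have degree about $\tau$ in
each of the $n+1$ groups of variables $(x_{i,\beta})_\beta$, and which vanishes
to order about $\tau$ along each set $u_l=0$. Its value on a family of jets is a
section of a line bundle of degree about $(n+1-\rho)\tau$. This value may be
zero, so we take the first nonzero derivative. Derivatives tangent to the
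$(k+1)$-dimensional cone over the jet cost nothing. When $F$ is allowed to move,
the other derivatives cost one unit of degree each, apart from an excess which
can be compensated. They involve only $n-k$ groups of variables, so there are at
most about $(n-k)\tau$ of them. Hence $\rho$ is at most about $(n+1)+(n-k)$.

\section{Proof of the main inequality}\label{se:proof}

\subsection{The auxiliary polynomial}
Let $M=(n+1)(L-1)$ be the number of indices $b$ with $|b|>0$. For an integer $W$
put
\[
\tau=\frac{W\Lambda}{M+1},\qquad e=\lceil(1-\eta)\tau\rceil .
\]

\begin{proposition}\label{prop:aux}
For $W$ large there is a finite set $\mathcal P$ of nonzero polynomials on
$\J\times S$, homogeneous in $x$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item Near every point of $\J^\circ\times S^\circ$, each $P\in\mathcal P$ lies in
the ideal $\prod_l(u_{l,\beta}:|\beta|\le m)^e$.
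\item For all real numbers $(c_b)_{|b|>0}$ there is $P\in\mathcal P$ all of whose
monomials $x^a$ satisfy
\[
\sum_{|b|=0}a_b\le\eta\tau,\qquad
\sum_{|b|>0}c_ba_b\le\frac{\tau}{\Lambda}\sum_{|b|>0}\frac{c_b}{|b|}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The unknowns.} Let $\Sigma$ be the set of lattice points of the simplex
$\{a\in\R_{\ge0}^M:\sum|b|a_b\le W\}$. The barycentre of this simplex has
coordinates $\tau/(\Lambda|b|)$. So the second inequality in (b) holds on a
half-space containing the barycentre. By Gr\"unbaum's theorem~\cite{Gru60}, such
a half-space contains at least a fraction $\exp(-1)>1/3$ of the volume. For $W$
large, uniformly in $(c_b)$, the inequality therefore defines a subset
$\Sigma'\subset\Sigma$ with $|\Sigma'|\ge|\Sigma|/3$.

It suffices to construct one polynomial for each of the finitely many subsets
$\Sigma'$ of this size. Put $p_0=\lfloor\eta\tau\rfloor$. We consider polynomials
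over the field $\C(S)$ which have degree at most $p_0$ in $x(0)$ and exponents in
$\Sigma'$ in the other variables. They form a space of dimension at least
$\frac13|\Sigma|\binom{p_0+n+1}{n+1}$.

\emph{The conditions.} Fix $l$, and put $g_l=(\partial F_l/\partial X_0)(x(0))$.
For $\beta\ne0$ we have
\[
u_{l,\beta}=dF_l(x(0))\,x_\beta+
(\text{terms of degree}\ge2\text{ and weight }|\beta|\text{ in the }x_b,\ |b|>0).
\]
Where $g_l\ne0$ we may thus replace the variables $x_{0,\beta}$, $\beta\neq0$, by
the $u_{l,\beta}$. By induction on $|\beta|$, $x_{0,\beta}$ is a polynomial of
weight $|\beta|$ in the new variables. Its coefficients are rational functions of
$x(0)$ with denominator $g_l^{2|\beta|-1}$, and by homogeneity they have degree
at most $0$. So $P$ becomes a polynomial of weight at most $W$ with coefficients
$h(x(0))/g_l^{2W}$, where $\deg h\le p_0+2dW$. We require the vanishing of the
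coefficients of all monomials of degree less than $e$ in the $u_{l,\beta}$. This
gives at most $\pi_W|\Sigma|\binom{p_0+2dW+n+1}{n+1}$ linear conditions, where
$\pi_W$ is the proportion of $a\in\Sigma$ with
$\sum_\beta a_{0,\beta}<(1-\eta)\tau$.

Take $M+1$ independent exponential variables of mean one, $M$ of which are
indexed as $\zeta_b$, and let $\Xi$ be the sum of all of them. The point
$(W\zeta_b/(|b|\Xi))_b$ is uniformly distributed in the simplex. Hence
\[
\lim_{W\to\infty}\pi_W\le
\mathrm{Prob}\Bigl(\sum_{\beta\ne0}\frac{\zeta_{0,\beta}}{|\beta|}
\le\bigl(1-\tfrac\eta2\bigr)\Lambda\Bigr)
+\mathrm{Prob}\Bigl(\Xi\ge\bigl(1+\tfrac\eta2\bigr)(M+1)\Bigr)
\le2\exp\Bigl(-\frac{\eta^2\Lambda}{16}\Bigr).
\]
The last step is Chernoff's bound with parameter $\mp\eta/4$, using
$\mathbb E\exp(s\zeta)\le\exp(s+s^2)$ for $|s|\le\frac12$. Since
$(M+1)/\Lambda\le2(n+1)m$, the ratio of the two binomial coefficients is at most
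\[
(1+2dW/p_0)^{n+1}\le\bigl(6d(n+1)m/\eta\bigr)^{n+1}
\]
for $W$ large. By~\eqref{eq:m}, the conditions for all $l$ together are fewer
than the unknowns. Take a nonzero solution $P$ and clear its denominators in $F$.

\emph{The ideal.} In $\J^\circ\times S^\circ$ the equations $u_{l,\beta}=0$,
$\beta\ne0$, define a tower of affine bundles over $(E\setminus0)\times S^\circ$,
which is smooth and irreducible. Our polynomial vanishes to order $e$ along a
dense open part of it, hence along all of it. This variety is invariant under
scaling of $x$, so we may replace $P$ by one of its nonzero homogeneous
components. Finally, fix a point of $\J^\circ\times S^\circ$. The $u_{l,\beta}$,
for those $l$ with $u_l=0$ at this point, are part of a system of local
coordinates. The intersection of the $e$th powers of the corresponding ideals is
therefore their product. The other ideals are trivial there, and (a) follows.
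\end{proof}

We fix $W$ and $\mathcal P$. From now on $F\in S^\circ$ satisfies the conclusion
of Lemma~\ref{lem:mult} for every $P\in\mathcal P$. This is the Zariski open
condition in Theorem~\ref{thm:alg}. We also fix a family of jets of rank $k$
for $F$.

\subsection{The choice of a jet}
Let $\cM_j$ be the kernel of the evaluation $S_j\otimes\cO_U\to H^j$ at
$\Phi(0)$. The bundle $\cM_1$ has degree $-1$ and lies in a trivial bundle. So
its slopes are $-\alpha_1\le\dots\le-\alpha_n\le0$, with $\sum\alpha_i=1$. Let
$\cW=\cM_1^{\ge-\alpha_{m+1}}$. It is a subbundle of corank at most $m$ and of
degree at least $-1$. For $j\ge1$ the bundle $\cM_j$ is a quotient of
$\cM_1\otimes S_{j-1}$. By (S1) and (S2),
\begin{equation}\label{eq:key}
\mu_{\min}(\Sym^j\cW\otimes\cM_{d_l-j})\ge-m\alpha_{m+1}-\alpha_1\ge-1
\qquad(0\le j\le m).
\end{equation}
This inequality is the reason why one pole per derivative is enough.

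The vectors $\partial_i\Phi(0)$ define a generically injective map
$\cO^k\to(H\otimes E)/\cO\Phi(0)=\cM_1^*\otimes H$. Let
$\ell_1(\Pi)\le\dots\le\ell_k(\Pi)$ be the orders of its elementary divisors at a
prime divisor $\Pi$. Put
\[
\Gamma_i=\sum_\Pi\ell_i(\Pi)\,\Pi,\qquad\Gamma=\Gamma_{2m},\qquad g=\deg\Gamma .
\]

\begin{lemma}\label{lem:generic}
Let $\iota\colon\C^m\to\C^k$ be a general linear map and $x(t)=\Phi(\iota t)$.
The map $\cW\to H\otimes A_1$ which takes $w$ to the linear part of $w(x(t))$ has
image containing $H(-\Gamma)\otimes A_1$, outside a set of codimension two.
\end{lemma}

\begin{proof}
The matrix of $\cO^k\to\cW^*\otimes H$ is obtained from the preceding one by
deleting at most $m$ rows. So its first $m$ elementary divisors have order at
most $\ell_{2m}(\Pi)$. At each of the finitely many $\Pi$ with $\ell_k(\Pi)>0$,
put this matrix in Smith normal form. For general $\iota$, the first $m$ rows of
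$\iota$ in the new basis form an invertible matrix at $\Pi$. Then all elementary
divisors of $\cO^m\to\cW^*\otimes H$ have order at most $\ell_{2m}(\Pi)$.

Away from these divisors and from a set of codimension two,
$\cO^k\to\cW^*\otimes H$ has rank at least $k-m\ge m+1$ at every point. At such a
point, the $\iota$ for which the composite is not injective form a set of
codimension at least two. So for general $\iota$ the composite is injective
there outside codimension two. The lemma follows by transposition.
\end{proof}

We fix such a section $x$ of $H\otimes E\otimes A$. Let
$\widehat\cV\subset H\otimes E$ be the saturation of the subsheaf $\cO^{k+1}$
generated by $\Phi(0)$ and the $\partial_i\Phi(0)$. Define
\[
\cV=\{\xi\in\widehat\cV:\ dF_l(x(0))\,\xi\in H^{d_l}(-\Delta_l)
\text{ for all }l\}.
\]

\begin{lemma}\label{lem:V}
One has $g\le2$, $\mu_{\min}(\cV)\ge0$ and $\deg\cV\ge4qmg$.
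\end{lemma}

\begin{proof}
Since $\widehat\cV\subset H\otimes E$ has rank $k+1$, we have
$(k+1-2m)g\le\sum_i\deg\Gamma_i=\deg\widehat\cV\le k+1$. This gives $g\le2$. By
Definition~\ref{def:jet}, $\cV$ contains $\cO^{k+1}$, so $\mu_{\min}(\cV)\ge0$.

At a prime divisor $\Pi$, the module $\widehat\cV/\cV$ embeds in a sum of $q$
cyclic modules, so it has $q$ generators. It is also a quotient of
$\widehat\cV/\cO^{k+1}$. Its length is thus at most the sum of the $q$ largest
$\ell_i(\Pi)$. Hence
$\deg\cV\ge\sum_{i\le k-q}\deg\Gamma_i\ge(k-q-2m)g\ge4qmg$.
\end{proof}

\subsection{Vector fields along the family}
For $2\le j\le m$ let
\[
\mathcal B_j=(H\otimes E\otimes A_j)\oplus
\bigoplus_l\bigl(\Sym^j\cW\otimes S_{d_l-j}\bigr).
\]
By multiplication of forms, a local section of $\bigoplus_j\mathcal B_j$ gives a
tangent vector $\theta=(\xi,G)$ to $\J\times S$ at $(x,F)$. Each form $G_l$
vanishes to order two at $x(0)$, and
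\[
du_l(\theta)=dF_l(x(t))\,\xi(t)+G_l(x(t)).
\]
Let $\cT\subset\bigoplus_j\mathcal B_j$ be the subsheaf, of full rank, defined by
$du_l(\theta)\in H^{d_l}(-\Delta_l)\otimes A$ for all $l$.

\begin{proposition}\label{prop:T}
One has $\mu_{\min}(\cT)\ge-1-mg$ and $\ex(\cT)\le qmgL$.
\end{proposition}

\begin{proof}
The sheaf $\cT$ is the kernel of a block triangular map
\[
\bigoplus_{j=2}^m\mathcal B_j\longrightarrow
\bigoplus_{j=2}^m\bigoplus_l H^{d_l}|_{\Delta_l}\otimes A_j .
\]
The diagonal blocks are surjective. Indeed, at any point of $U$ the forms
$dF_l(x(0))$, for those $\Delta_l$ passing through the point, are independent
because $F\in S^\circ$. So $\cT$ is an iterated extension of the kernels $\cT_j$
of the diagonal blocks.

Let $\varphi_l\colon\Sym^j\cW\otimes S_{d_l-j}\to H^{d_l}\otimes A_j$ take $G_l$
to the part of degree $j$ of $G_l(x(t))$. We claim that
$\mu_{\min}(\ker\varphi_l)\ge-1$. Let $\mathcal K_j$ be the kernel of
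$\Sym^j\cW\to H^j\otimes A_j$. There is an exact sequence
\[
0\to\Sym^j\cW\otimes\cM_{d_l-j}\to\ker\varphi_l\to
\mathcal K_j\otimes H^{d_l-j}\to0 .
\]
The left term is covered by~\eqref{eq:key}. The sheaf $\mathcal K_1$ lies in a
trivial bundle and has degree at least $-1-m$, so
$\mu_{\min}(\mathcal K_1)\ge-1-m$. The map
$\mathcal K_1\otimes\Sym^{j-1}\cW\to\mathcal K_j$ is generically surjective, so
$\mu_{\min}(\mathcal K_j)\ge-m-2$. The claim follows from $d_l-j\ge m+1$.

Now let
\[
\cG_j=\Bigl(H\otimes E\oplus\bigoplus_lH^{d_l}(-\Delta_l)\Bigr)\otimes A_j .
\]
As $\deg\Delta_l\le d_l+1$, we have $\mu_{\min}(\cG_j)\ge-1$. Map $\cT_j$ to
$\cG_j$ by $(\xi,G)\mapsto\bigl(\xi,(dF_l(x(0))\xi+\varphi_l(G_l))_l\bigr)$. The
kernel is $\bigoplus_l\ker\varphi_l$, and the cokernel embeds in
$\bigoplus_l\operatorname{coker}\varphi_l$. By Lemma~\ref{lem:generic}, the image
of $\varphi_l$ contains $H^{d_l}(-j\Gamma)\otimes A_j$. So the image of $\cT_j$
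contains $\cG_j(-j\Gamma)$, and its cokernel has degree at most $qjgL_j$. By (S1)
and (S3), $\mu_{\min}(\cT_j)\ge-1-jg$ and $\ex(\cT_j)\le qjgL_j$. The proposition
follows by extension.
\end{proof}

The few coordinates of order $0$ and $1$ can be treated crudely. We put
\[
\widetilde\cT=\bigl(H(-\Delta)\otimes E\otimes(A_0\oplus A_1)\bigr)\oplus\cT .
\]
The first summand is semistable of slope $1-\rho$. We trivialize $H$ at the
generic point. Then $\widetilde\cT_\K$ contains $N=E\otimes A\otimes\K$, the
space of all tangent vectors which do not move $F$.

\subsection{The first nonzero derivative}
Let $P\in\mathcal P$ have degree $h$ in $x$. For
$\theta=(\xi,G)\in\widetilde\cT_\K$ and $v\in\cV_\K\otimes A_m$, expand
\[
P(x+v+\xi,F+G)=\sum_{j\ge\nu}P_j(\theta;v),\qquad P_\nu\neq0,
\]
where $P_j$ is homogeneous of degree $j$ in $\theta$ and polynomial in $v$.

\begin{proposition}\label{prop:lead}\mbox{}
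\begin{enumerate}[\upshape(i)]
\item The polarization of each component of $P_\nu$ homogeneous in $v$ is a
multilinear morphism from copies of $\widetilde\cT$ and $\cV\otimes A_m$ to
$H^h(-e\Delta)$.
\item The polynomial $Q(\xi;v)=P_\nu((\xi,0);v)$, for $\xi\in N$, is nonzero. It
is unchanged when $\xi$ is translated by an element of $\cV_\K\otimes A_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $R$ be the local ring of a prime divisor of $U$, with uniformizer
$\varpi$, and let $\delta_l$ be the multiplicity of $\Delta_l$ there. Trivialize
$H$, and let $\theta$ and $v$ be sections over $R$. We must show that
$P_\nu(\theta;v)$ is divisible by $\varpi^{e\sum\delta_l}$.

Put $y=x+v$. As $\mm A_m=0$, we have $u_l(y,F)=u_l(x,F)+dF_l(x(0))v$, which is
divisible by $\varpi^{\delta_l}$. The values of $du_l(\theta)$ at $y$ and at $x$
differ by
\[
d^2F_l(x(0))(v,\xi(0))+dG_l(x(0))\,v .
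\]
The second term is zero, and $\xi(0)$ vanishes on $\Delta$. So
$du_l|_y(\theta)$ is also divisible by $\varpi^{\delta_l}$.

Let $I=\{l:\delta_l>0\}$. The partial differential of $(u_l)_{l\in I}$ with
respect to $x$ is surjective at $(y,F)$ over $R$. We can therefore solve
\[
u_l(y+\xi_s,F+sG)=u_l(y,F)+s\,du_l|_y(\theta)\qquad(l\in I)
\]
order by order, with $\xi_s=s\xi+O(s^2)$ having coordinates in $R[[s]]$. By
Proposition~\ref{prop:aux}(a), $P(y+\xi_s,F+sG)$ is divisible by
$\varpi^{e\sum\delta_l}$. The higher terms of $\xi_s$ lie in
$N\subset\widetilde\cT_\K$. Since $P_j=0$ for $j<\nu$, the coefficient of $s^\nu$
in this series is $P_\nu(\theta;v)$. This proves the divisibility.

(ii) Regard the coordinates of $v$ as indeterminates. Then
\[
\mult_{(x+v,F)}P\le\nu\le\mult_{x+v}P(\cdot,F),
\]
and the outer terms are equal by Lemma~\ref{lem:mult}. So $Q\ne0$. The
derivatives of $P(\cdot,F)$ of order less than $\nu$ vanish on the whole affine
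space $x+\cV_\K\otimes A_m$. Differentiating them along this space gives the last
assertion.
\end{proof}

\subsection{Comparison of degrees}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
\emph{Step 1: coordinates.} By Lemma~\ref{lem:basis}(ii) there is a set
$I_0\subset\{0,\dots,n\}$ of $k+1$ indices such that the $X_i$, $i\in I_0$, are
the coordinates of a transverse basis of $\cV_\K$. Their labels $\sigma_i$ are
the slopes of $\cV$. Thus $\sigma_i\ge0$ and $\sum\sigma_i=\deg\cV$. Call an index
$b=(i,\beta)$ \textsl{special} if $i\in I_0$ and $|\beta|=m$. The special $x_b$
are coordinates on $\cV_\K\otimes A_m$.

For $|\beta|\ge2$, the vectors $t^\beta x(t)$ and
$t^\beta(\partial_i\Phi)(\iota t)$, with $G=0$, are global sections of $\cT$, by
Euler's formula and the chain rule. So they lie in $\cT^{\ge0}$. Their leading
terms span $\cV_\K\otimes\mm^2$. Hence the vectors $\ee_i\otimes t^\beta$ with
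$i\notin I_0$ and $|\beta|\ge2$ span $E\otimes\mm^2\otimes\K$ modulo vectors with
$\mu\ge0$.

Give this space the filtration $\min(\mu,0)$ and apply
Lemma~\ref{lem:basis}(i). We get a transverse basis made of the nonspecial
coordinate vectors, with labels $-w_b\le0$, and of a basis of
$\cV_\K\otimes A_m$, with labels $0$. Moreover $w_b=0$ if $i\in I_0$. The
negative labels occur among the slopes of $\cT$, with at most the same
multiplicities. So Proposition~\ref{prop:T} gives
\begin{equation}\label{eq:w}
w_b\le1+mg\quad(|b|\ge2),\qquad\sum_{|b|\ge2}\max(0,w_b-1)\le qmgL .
\end{equation}
For $|b|\le1$ put $w_b=\rho$. Adding these coordinate vectors, we obtain a
transverse basis of $N$ for a filtration which is bounded above by the one
induced from $\widetilde\cT$.

\emph{Step 2: a monomial of $P$.} Put $c_b=1+w_b$ for nonspecial $b$, and
$c_b=1-\sigma_i$ for special $b=(i,\beta)$. Choose $P\in\mathcal P$ for these
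numbers by Proposition~\ref{prop:aux}(b). By Proposition~\ref{prop:lead}(ii), in
our basis of $N$,
\[
Q(\xi;v)=\sum_{|\gamma|=\nu}\frac{\partial^\gamma P(x+v,F)}{\gamma!}\,\xi^\gamma,
\]
where $\gamma$ involves only nonspecial indices. Let $Q'$ be the part of $Q$ of
highest degree in $v$. By Proposition~\ref{prop:lead}(i), (S2) and
Lemma~\ref{lem:basis}(iii), applied on $N\oplus(\cV_\K\otimes A_m)$, the
polynomial $Q'$ has a monomial $\xi^\gamma v^\kappa$ with
\begin{equation}\label{eq:mon}
-\sum_{b\text{ nonspecial}}w_b\gamma_b
+\sum_{b=(i,\beta)\text{ special}}\sigma_i\kappa_b\le h-e\rho .
\end{equation}

The part of highest degree in $v$ is unchanged if we use the variables $x_b+v_b$,
for special $b$, in place of the $v_b$. In these variables a monomial $x^a$ of $P$
contributes to $\partial^\gamma P(x+v,F)$ only if $a\ge\gamma$. Its contribution
is then divisible by $\prod_{b\text{ special}}(x_b+v_b)^{a_b}$, because no special
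variable has been differentiated. Therefore $P$ has a monomial $x^a$ with
$a_b\ge\gamma_b$ for nonspecial $b$ and $a_b\le\kappa_b$ for special $b$. Since
$h=\sum a_b$ and all $w_b,\sigma_i$ are nonnegative, \eqref{eq:mon} gives
$e\rho\le\sum_bc_ba_b$. By the choice of $P$,
\begin{equation}\label{eq:main}
(1-\eta)\rho\le\eta(1+\rho)+\frac1\Lambda\sum_{|b|>0}\frac{c_b}{|b|}.
\end{equation}

\emph{Step 3: the sum.} We bound the contributions to $\sum_{|b|>0}c_b/|b|$.
\begin{itemize}
\item The terms $1$ in the $c_b$ contribute $(n+1)\Lambda$.
\item The $w_b$ with $|b|=1$ contribute $(n+1)m\rho\le\eta\rho\Lambda$.
\item The numbers $\min(w_b,1)$ with $|b|\ge2$ contribute at most
$(n-k)\Lambda$, as they vanish for $i\in I_0$.
\item There are at most $3(2/3)^{m/2}L_m$ multi-indices $\beta$ with
$|\beta|<m/2$. By~\eqref{eq:w}, $g\le2$ and~\eqref{eq:m}, the numbers
$\max(0,w_b-1)$ with $2\le|b|<m/2$ contribute at most
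$3(n+1)m(2/3)^{m/2}L_m\le\eta\Lambda$.
\item By~\eqref{eq:w}, the numbers $\max(0,w_b-1)$ with $|b|\ge m/2$ contribute at
most $2qgL$.
\item By Lemma~\ref{lem:V}, the terms $-\sigma_i$ contribute
$-(L/2m)\deg\cV\le-2qgL$.
\end{itemize}
The last two bounds cancel. So~\eqref{eq:main} becomes
\[
(1-3\eta)\rho\le2n+1-k+2\eta\le(1+\eta)(2n+1-k).
\]
Since $(1+\eta)/(1-3\eta)<1+8\eta=1+\varepsilon$, the theorem follows.
\end{proof}

\section{Applications in hyperbolicity}\label{se:appl}

\subsection{From a holomorphic map to a family of jets}
Let $\Omega$ be $\C^p$ or $\C\times\D^{k-1}$, where $\D$ is the unit disc. Let
$f=(f_0,\dots,f_n)$ be a reduced representation of a meromorphic map
$\Omega\dashrightarrow\PP^n$ which has rank $k$ in the first $k$ variables. Let
$\omega_j$ be the invariant probability measures on a sequence of spheres, or of
tori, centred at $0$ with radii at least $1/2$. The $\omega_j$-means of a
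plurisubharmonic function are bounded below, and those of a pluriharmonic
function are constant.

For a nonzero tuple $\Psi$ of meromorphic functions, let $T_j(\Psi)$ be the mean
of the logarithm of the norm of a reduced representation. It is defined up to
$O(1)$, and it is at most $\int\log\|\Psi\|\,d\omega_j+O(1)$ if $\Psi$ is
holomorphic. Put $T_j=T_j(f)$. We call the sequence \textsl{good} if
$T_j\to\infty$ and
\begin{equation}\label{eq:LD}
\int\log^+|\partial^\gamma y/y|\,d\omega_j=o(T_j)
\qquad(\gamma\in\N^k,\ |\gamma|\le m)
\end{equation}
for all the functions $y=f_{i'}/f_i$ and $y=F_l(f)/f_i^{d_l}$. Here and below we
omit fractions whose numerator or denominator vanishes identically. If
$F_l(f)\not\equiv0$, let $h_l$ be a holomorphic function whose divisor is that of
$F_l(f)$ truncated at level $m$, and put $N_{j,l}=\int\log|h_l|\,d\omega_j$.
Limits in $j$ are taken along a fixed nonprincipal ultrafilter.

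\begin{lemma}\label{lem:transfer}
A good sequence gives a family of jets of rank $k$ with
$\deg\Delta_l\ge d_l-\lim N_{j,l}/T_j$ if $F_l(f)\not\equiv0$, and
$\deg\Delta_l=d_l+1$ if $F_l(f)\equiv0$.
\end{lemma}

\begin{proof}
Consider the holomorphic tuples
\[
\Psi=\bigl(f_i^{m+1}\partial^\gamma(f_{i'}/f_i)\bigr)_{i,i',|\gamma|\le m},
\qquad
\Psi_l=\bigl(f_i^{d_l+m}\partial^\gamma(F_l(f)/f_i^{d_l})\bigr)_{i,|\gamma|\le m}.
\]
Let $Z$ be a smooth projective model of the field generated by the ratios of the
entries of $\Psi$. Choose it so that $f$, $\Psi$ and the $\Psi_l$ define morphisms
to projective spaces. Let $H$ be the pullback of $\cO(1)$ by the first of them.
Then $\Psi$ is a tuple of rational sections of $H^{m+1}$ which generates
$H^{m+1}(B)$ for an effective divisor $B$, and $H^{m+1}(B)$ is big.

For a globally generated line bundle $\cL$ on $Z$, define $T_j(\cL)$ by a tuple of
generating sections, viewed on $\Omega$. Up to $O(1)$ this is independent of the
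tuple and additive in $\cL$. If $\cL'\otimes\cL^{-1}$ has a nonzero section, then
a tuple for $\cL$ is proportional to part of a tuple for $\cL'$, so
$T_j(\cL)\le T_j(\cL')+O(1)$. By~\eqref{eq:LD},
$T_j(\Psi)\le(m+1)T_j+o(T_j)$. By bigness, $T_j(\cL)=O(T_j)$ for every $\cL$. So
$\deg\cL=\lim T_j(\cL)/T_j$ extends to a degree on $Z$, with $\deg H=1$ and
$\deg B=0$. It descends to $U_0=Z\setminus B$.

If $F_l(f)\not\equiv0$, the tuple $\Psi_l$ is regular on $U_0$ and generates
$H^{d_l+m}(-\Delta_l)$ for an effective divisor $\Delta_l$. The nonzero section
$F_l(f)$ of $H^{d_l}$ vanishes on $\Delta_l$, so $\deg\Delta_l\le d_l$. The tuple
$h_l\Psi_l/F_l(f)$ is holomorphic. By~\eqref{eq:LD} we get
$T_j(\Psi_l)\le mT_j+N_{j,l}+o(T_j)$, which is the stated lower bound. If
$F_l(f)\equiv0$, take for $\Delta_l$ any effective divisor of $H^{d_l+1}$.

On the open set $X_i\ne0$ of $U_0$, multiply the Taylor polynomial of order $m$ of
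$f/f_i$ by $X_i$. This gives a local section $\Phi$ with the required properties.
Two such sections differ by a unit with constant term $1$. Taking logarithms, these
units define a torsor $U\to U_0$ under a trivial vector bundle, and on $U$ we get
a global section $\Phi$. We have $\Pic(U)=\Pic(U_0)$. If the pullback of $\cL$ has
a nonzero section, its terms of highest degree along the fibres give a nonzero
section of $\cL$. So $\deg$ is still a degree on $U$.
\end{proof}

\begin{proof}[Proof of the Defect Relation]
Permute the variables so that $f$ has rank $k$ in the first $k$ of them. By
Vitter's logarithmic derivative lemma~\cite{Vit77}, \eqref{eq:LD} holds on spheres
whose radii tend to infinity outside a set of finite measure. (For rational $f$
the left side of~\eqref{eq:LD} is bounded.) By Jensen's formula,
$T_j=T_f(r_j)+O(1)$ and $N_{j,l}=N_f^{[m]}(r_j,D_l)+O(1)$. If the inequality
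failed along such a sequence of radii, Lemma~\ref{lem:transfer} would give
$\rho\ge(1+\varepsilon)(2n+1-k)$. This contradicts Theorem~\ref{thm:alg}.
\end{proof}

\subsection{\texorpdfstring{$k$}{k}-analytic hyperbolicity}

\begin{lemma}\label{lem:good}
Let $f\colon\C\times\B^{k-1}\to\PP^n$ be holomorphic and of rank $k$ at some
point. After a translation and a dilation of the variables, its restriction to
$\C\times\D^{k-1}$ has a good sequence of tori.
\end{lemma}

\begin{proof}
Choose the origin so that the nonzero functions $\partial^\gamma y$
in~\eqref{eq:LD} are finite and nonzero there. For $R\ge1$ and
$\frac12\le s<1$, consider the torus $|z_1|=Rs$, $|z_2|=\dots=|z_k|=s$. Let
$T_R(s,y)$ be the corresponding characteristic of the pair $(1,y)$, and $T_R(s)$
that of $f$.

We use the estimate of Gol'dberg and Grinshtein~\cite{GG76}: a meromorphic
function $\psi$ on the disc of radius $r'>r$ with $\psi(0)=1$ satisfies
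\[
m(r,\psi'/\psi)\le\log^+\frac{r'\,T(r',\psi)}{r(r'-r)}+6 .
\]
Let $y=y_1/y_2$ with $y_1,y_2$ coprime and nonzero at the origin, and let
$s<s'<1$. Apply the estimate in the variable $z_i$ to $\psi=y/y|_{z_i=0}$, the
other variables being on the torus. Then $T(r',\psi)$ is at most the circle mean
of $\log\max(|y_1|,|y_2|)$, plus the value at $z_i=0$ of
$\log\max(|y_1|,|y_2|)-\log|y_1y_2|$. By plurisubharmonicity, its mean over the
other variables is at most $2T_R(s',y)+O(1)$. By concavity of the logarithm, the
mean of $\log^+|\partial_iy/y|$ on the torus is at most
\[
\log^+T_R(s',y)+\log\frac1{s'-s}+O(1),
\]
uniformly in $R$. Also, $T_R(s,\partial_iy)$ is at most this mean plus
$2T_R(s,y)+O(1)$. Iterating $m$ times, we bound the left side of~\eqref{eq:LD} by
$O\bigl(1+\log^+T_R(s')+\log\frac1{s'-s}\bigr)$.

Almost every curve $f(\cdot,z_2,\dots,z_k)$ is nonconstant, so
$T_R(\frac12)\to\infty$ as $R\to\infty$. For $R$ large there is
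$s\in[\frac12,\frac34]$ such that $s'=s+1/T_R(s)$ satisfies
$T_R(s')\le2T_R(s)$. Otherwise, iterating $s\mapsto s'$ from $\frac12$ would make
$T_R$ unbounded on $[\frac12,\frac34]$. These tori form a good sequence.
\end{proof}

The obstruction in low degree comes from lines, and is classical.

\begin{lemma}\label{lem:lines}
If $k\le n$ and $d\le2n+1-k$, the complement of a general hypersurface of degree
$d$ is not $k$-analytically hyperbolic.
\end{lemma}

\begin{proof}
The case $d=1$ is clear. Suppose first that $d\ge n+1$. Choose integers
$0=j_2<j_3<\dots<j_{n+1}=d-2$ with gaps $1$ or $2$. Exactly $2n-d$ gaps equal $1$.
Let
\[
F_0=X_0X_1^{d-1}+\sum_{i=2}^nX_iX_1^{j_i}X_0^{d-1-j_i},\quad
\mathbf p=\ee_0+\sum_{i\ge1}p_i\ee_i,\quad
\mathbf q=\ee_1+\sum_{i\ge2}q_i\ee_i .
\]
Consider the equations $F(\mathbf p+t\mathbf q)\equiv0\bmod t^{d-1}$. Their
linearization in $(\mathbf p,\mathbf q)$ at $(\ee_0,\ee_1,F_0)$ is
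\[
(d-1)p_1t^{d-2}+\sum_{i=2}^n(p_i+q_it)\,t^{j_i}\mod t^{d-1},
\]
which is surjective. For each $i$ with $j_{i+1}=j_i+1$, its kernel contains a
variation of the line with normal component $t\ee_i-\ee_{i+1}$, where
$\ee_{n+1}=0$. These $2n-d$ vectors are independent for $t\ne0$.

So for all $F$ near $F_0$ the solutions form a smooth family of lines sweeping out
dimension at least $2n+1-d$. On these lines
$F(s\mathbf p+t\mathbf q)=t^{d-1}(as+bt)$ with $a\ne0$. This is a constructible
condition on $F$, so it holds for general $F$. The entire curves
$z\mapsto(\exp(z)-b)\mathbf p+a\mathbf q$ avoid $F=0$, and a suitable subfamily
with $k-1$ parameters gives a map of rank $k$.

If $2\le d\le n$, use the same $F_0$ with $d-1$ in place of $n$. The remaining
coordinates vary freely to first order, and the lines sweep out dimension $n$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Lemma~\ref{lem:lines} gives the necessity in (1). If some degree exceeds
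$(n+2)^{4n+10}$, both assertions are known: a general hypersurface of such a degree
is Kobayashi hyperbolic~\cite{Bro17,Den20}, and so is its
complement~\cite{BD19}.

Otherwise take $\varepsilon=1/(2n)$, with $q=1$ in (1) and $q=c$ in (2). The first
condition of~\eqref{eq:hyp} holds for $m=\lceil C_1\log n\rceil$, with $C_1$
absolute. The other two then follow from the hypotheses if $C$ is large enough.
For general $F$, Theorem~\ref{thm:alg} shows that every family of jets of rank $k$
has $\rho<2n+2-k$.

Suppose that there is a map of rank $k$ from $\C\times\B^{k-1}$. By
Lemmas~\ref{lem:good} and~\ref{lem:transfer} it gives a family of jets of rank
$k$. In case (1) the function $F_1(f)$ has no zeros, so $\rho=d\ge2n+2-k$. In case
(2) we have $\rho=\sum_l(d_l+1)\ge2n+2-k$. Both are contradictions.
\end{proof}

\end{document}
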